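\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[left=30mm,right=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\nf}{\operatorname{nf}}

\title[Word and conjugacy problems for free-by-cyclic groups]{Nearly-linear solutions to the word and conjugacy problems for free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the word and conjugacy problems in any free-by-cyclic group can be solved in time $O(n\log^6 n)$ on a random access machine, and in time $O(n\log^c n)$ on a Turing machine, where $c$ depends on the group. The main step is the case of polynomially growing monodromy. The same bounds follow for the twisted conjugacy problem and the orbit problem of a free group automorphism.
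\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the following theorem.

\begin{thm}\label{thm:main}
Let $G=F\rtimes_\phi\Z$, where $F$ is a finitely generated free group. The word problem and the conjugacy problem in $G$ can be solved deterministically
\begin{itemize}
\item in time $O(n\log^c n)$ on a multi-tape Turing machine, where $c$ depends on $G$, and
\item in time $O(n\log^6 n)$ on a random access machine.
\end{itemize}
Within the same bounds one can compute a normal form for elements of $G$ whose length is at most a constant multiple of their word length.
\end{thm}

Free-by-cyclic groups have at most quadratic Dehn function \cite{BG}, and Schleimer solved their word problem in polynomial time using compressed words \cite{Sch}. Their conjugacy problem was solved by Bogopolski, Martino, Maslakova and Ventura \cite{BMMV}, see also \cite{BG}. Efficient algorithms are known in special cases. When $G$ is hyperbolic, both problems take linear time (for conjugacy, on a random access machine \cite{EH}). When $G$ is a 3-manifold group, the word problem takes nearly-linear time by the work of Sisto and Zbinden \cite{SZ}. Bridson, Riley and Sale solved the conjugacy problem in polynomial time for one family with polynomially growing monodromy \cite{BRS1}, and they survey the general case in \cite{BRS2}. We know of no earlier nearly-linear algorithm, for either problem, that covers all free-by-cyclic groups. Some of these groups are not subgroups of CAT(0) groups \cite{Ger}, so one cannot appeal to algorithms for right-angled Artin groups.

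The theorem applies to two problems about free groups, first shown to be decidable in \cite{BMMV} and \cite{Bri} respectively.

\begin{cor}\label{cor:orbit}
Fix $\phi\in\operatorname{Aut}(F)$. Given $u,v\in F$, one can decide the following within the bounds of Theorem \ref{thm:main}.
\begin{enumerate}
\item Is there $x\in F$ with $v=xu\phi(x)^{-1}$?
\item Is there $k\in\Z$ such that $\phi^k(u)$ is conjugate to $v$?
\end{enumerate}
\end{cor}

A free-by-cyclic group is hyperbolic relative to mapping tori of polynomially growing automorphisms. We call the latter \emph{polynomial groups}, see Definition \ref{def:poly}, and they are the heart of the matter.

\begin{thm}\label{thm:poly}
Let $P$ be a polynomial group of rank $r$. One can compute a normal form in $P$, and solve the conjugacy problem in $P$, in time $O(n\log^r n)$ on a Turing machine and in time $O(n\log^5n)$ on a random access machine.
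\end{thm}

Our starting point is the method of \cite{SZ} for admissible graphs of groups. There, reductions are scheduled in logarithmically many rounds, and the words produced are kept no longer than a constant times the subwords they replace. In a chain of nested reductions, the long element in the middle is either carried along without being read, or is bounded by the short words flanking it. We use the divide-and-conquer version of this schedule, which is due to Schleimer and is described in a remark in \cite{SZ}. The alternative for the middle element comes in \cite{SZ} from central extensions of hyperbolic groups, which are not available here. We obtain it instead from \emph{centre functions}. These assign a canonical height to a pair of non-parallel cosets of cyclic subgroups. They also select a canonical reduced word for an element or a conjugacy class, which turns conjugacy into string matching.

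To pass from Theorem \ref{thm:poly} to Theorem \ref{thm:main} we apply the same schedule to relative geodesics.

\begin{prop}\label{prop:relhyp}
Let $G$ be a finitely generated torsion-free group, hyperbolic relative to $P_1,\dots,P_s$. Suppose that in each $P_i$ one can compute a normal form and solve the conjugacy problem in time $O(n\log^a n)$. Then the same can be done in $G$ in time $O(n\log^{a+1}n)$.
\end{prop}

The use of least geodesics and string matching in its proof is adapted from Epstein and Holt \cite{EH}. Earlier algorithms for relatively hyperbolic groups are in \cite{Farb,Bum,AC}.

\subsection{Outline}
Section \ref{sec:prelim} fixes conventions and recalls how polynomial groups split. In Section \ref{sec:aux} we prove Proposition \ref{prop:relhyp}, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:orbit} from Theorem \ref{thm:poly}. Section \ref{sec:perspective} describes the obstacles to Theorem \ref{thm:poly}, and Section \ref{sec:poly} contains its proof.

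\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions on algorithms}
The group is always fixed. Implied constants may depend on it, and any finite table of facts about it may be built into the machine. Our random access machines have registers of $O(\log n)$ bits. Apart from Lemma \ref{lem:ram}, all algorithms are described for multi-tape Turing machines, which a random access machine simulates with constant overhead.

We write $\log n$ for $\log_2(n+2)$. If a subroutine takes time $O(n\log^an)$, then so do $O(n)$ calls to it on inputs of total length $O(n)$. Integers are stored in unary, so that a counter can be changed by $k$, or compared with $k$, in time $O(|k|+1)$. The residue of a counter modulo a fixed integer can be kept in the state. The first occurrence of one string in another can be found in linear time \cite{FP}, and hence so can a rotation taking one string to another.

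\begin{defn}
A \emph{normal form} on a finitely generated group assigns to each element $g$ a word $\nf(g)$ representing it, with $|\nf(g)|\le K|g|$ for a constant $K$. To \emph{compute} it means to output $\nf(g)$ given any word for $g$. This solves the word problem.
\end{defn}

If an algorithm turns any word of length $n$ into a word of length $O(n)$ that depends only on the element represented, then the bound $K|g|$ is automatic: apply the algorithm to a geodesic word.

\subsection{Graphs of groups}
We follow \cite[Section I.5]{Ser}. An oriented edge $e$ of a finite graph of groups has a reverse $\bar e$ and a terminal vertex $e^+$. Let $C_e\le G_{e^+}$ be the image of its edge group. The path group is generated by the vertex groups and the edges, subject to $\bar e=e^{-1}$ and to the relations saying that conjugation by $e$ is the given isomorphism $C_e\to C_{\bar e}$.

A \emph{path word} is a word
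\[w=z_0e_1z_1\cdots e_mz_m,\]
where $e_1,\dots,e_m$ is an edge path and each \emph{piece} $z_i$ is a word in the generators of the appropriate vertex group. Closed path words at a base vertex represent the fundamental group. One converts between these and words in any finite generating set by substitution.

A \emph{pinch} is a subword $ez\bar e$ with $z\in C_e$, and $w$ is \emph{reduced} if it has no pinch. A reduced word describes a geodesic of length $m$ in the Bass--Serre tree. Two reduced words for the same element have the same edges, and differ by moving elements of edge groups across these edges.

\subsection{Polynomial groups}

\begin{defn}\label{def:poly}
A \emph{polynomial group of rank $r$} is a group $P$ with a non-zero homomorphism $h\colon P\to\Z$, called the \emph{height}, such that $F=\ker h$ is free of rank $r$ and the following holds. For all $g\in P$ and $x\in F$, the length in $F$ of $g^kxg^{-k}$ is bounded by a polynomial in $|k|$.
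\end{defn}

The last condition is equivalent to the monodromy being a polynomially growing outer automorphism in the usual sense, see \cite{Lev}. It passes to finitely generated subgroups of $F$, since these are undistorted. We need the following result of Gautero--Lustig, Ghosh and Dahmani--Li.

\begin{thm}[\cite{GL,Gho,DL}]\label{thm:structure}
Let $G=F\rtimes\Z$ with $F$ free of finite rank. Either $G$ is polynomial, or it is hyperbolic relative to a finite, possibly empty, collection of polynomial subgroups.
\end{thm}

Call a subgroup $C\le P$ \emph{transverse} if it is non-trivial and $h$ is injective on it. For $k\in h(C)$ let $C[k]$ be the element of $C$ of height $k$. We spell it as a power of a fixed word, so that its length is $O(|k|)$. Splittings as in the next lemma are well known, compare \cite{Mac}.

\begin{lem}\label{lem:split}
A polynomial group $P$ of rank $r\ge1$ is the fundamental group of a finite graph of groups whose edge groups are transverse and whose vertex groups, with the restriction of $h$, are polynomial of rank less than $r$.
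\end{lem}

\begin{proof}
Write $P=F\rtimes_\phi\langle t\rangle$. If $r=1$, then $P$ acts on a line with $F$ acting by translations. If $r\ge2$, we use \cite[Theorem II.1]{GJLL}. It provides a non-trivial minimal action of $F$ on an $\R$-tree $T$ with trivial arc stabilisers, and a homothety $H$ of $T$ with stretch factor $\lambda\ge1$ and $\phi(x)H=Hx$ for all $x\in F$. Moreover $T$ is simplicial if $\lambda=1$. As $\phi$ multiplies translation lengths by $\lambda$, polynomial growth forces $\lambda=1$, and we let $t$ act by $H$.

In both cases, after subdividing, $P$ acts without inversions on a simplicial tree. The subgroup $F$ acts cocompactly, with trivial edge stabilisers and with proper free factors as vertex stabilisers. Since there are finitely many $F$-orbits, $h$ is non-zero on every stabiliser in $P$. The lemma follows.
\end{proof}

For such a splitting, extend $h$ to the path group by giving each edge the height of its stable letter. Then $C_{\bar e}[k]\,e=e\,C_e[k]$. Given $p_i\in h(C_{e_i})$ for $1\le i\le m$, the \emph{shift by $(p_i)$} of a path word makes the replacements
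\begin{equation}\label{eq:shift}
z_i\longmapsto C_{e_i}[-p_i]\;z_i\;C_{\bar e_{i+1}}[p_{i+1}],
\end{equation}
where the left factor is omitted for $i=0$ and the right factor for $i=m$. Two reduced words represent the same element exactly when they differ by a shift, pieces being compared as group elements. We will often use that an element of height zero which fixes an edge of the Bass--Serre tree is trivial.

\section{Auxiliary algorithms and the proof of Theorem \ref{thm:main}}\label{sec:aux}

\subsection{Relative geodesics}
Let $G$ and the $P_i$ be as in Proposition \ref{prop:relhyp}, and let $X$ be a finite symmetric generating set of $G$. A \emph{letter} is an element of $X$ or a non-trivial element of some $P_i$, these alphabets being regarded as disjoint. Let $\Gamma$ be the Cayley graph on all letters, with metric $d$, and let $d_X\ge d$ be the word metric of $X$. An edge of a cycle labelled by a $P_i$-letter is \emph{isolated} if no other $P_i$-edge of the cycle lies in the same coset of $P_i$. We use the following results of Osin.

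\begin{enumerate}[label=(R\arabic*)]
\item\label{R:thin} $\Gamma$ is hyperbolic. There is an integer $\sigma\ge1$ such that every vertex on a side of a geodesic triangle is within $d_X$-distance $\sigma$ of a vertex on another side \cite[Theorem 3.26]{Os1}. For quadrilaterals the same holds with $2\sigma$.
\item\label{R:isolated} There is $D\ge1$ such that, in any geodesic $k$-gon, the $X$-lengths of those sides that are isolated edges sum to at most $Dk$ \cite[Proposition 3.2]{Os3}.
\item\label{R:malnormal} The $P_i$ are undistorted, and $P_i\cap gP_jg^{-1}$ is trivial unless $i=j$ and $g\in P_i$ \cite[Lemma 5.4, Proposition 2.36]{Os1}.
\item\label{R:lox} A non-trivial element that is not conjugate into any $P_i$ is loxodromic on $\Gamma$, with stable translation length bounded below by a positive constant \cite[Theorem 4.25]{Os1}. It lies in a unique maximal virtually cyclic subgroup \cite[Theorem 4.3]{Os2}. This subgroup is cyclic as $G$ is torsion-free, so roots of such elements are unique.
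\item\label{R:acyl} The action on $\Gamma$ is acylindrical: for every $\epsilon$ there are $R$ and $N_1$ such that at most $N_1$ elements move each of two given points, at distance at least $R$, by at most $\epsilon$ \cite[Proposition 5.2]{Os4}.
\end{enumerate}

Each letter is stored between an opening and a closing marker, and a $P_i$-letter is stored as $i$ followed by its normal form. The \emph{size} of a word is the length of the stored string, while $\ell(w)$ is its number of letters. Order the letters by the shortlex order of their strings. By \ref{R:thin} there are finitely many geodesics between two vertices, and we call the one with lexicographically first label \emph{least}. Translates and subpaths of least geodesics are least.

Let $\nf(g)$ be the label of the least geodesic from $1$ to $g$. Its size is $O(|g|_X)$. Indeed, close it up by a shortest word in $X$. All its peripheral edges are isolated in the resulting cycle, so \ref{R:isolated} and \ref{R:malnormal} apply. Thus $\nf$, spelled out in $X$, is a normal form.

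\begin{lem}\label{lem:bounded}
Fix $L$. Given a word $w$ of size $n$ with $\ell(w)\le L$, in time $O(n\log^an)$ one can decide whether $w$ is trivial in $G$ and list all letters that represent the same element as $w$.
\end{lem}

\begin{proof}
If there are no peripheral subgroups, there are finitely many inputs. Otherwise it suffices to decide whether $w\in P_i$, and if so to find its normal form in $P_i$. This decides triviality, and then equality with each element of $X$.

Allow trivial $P_j$-letters for the moment, and add a trivial $P_i$-letter at each end of $w$. Call a letter \emph{short} if its $X$-length is at most $D(L+1)$. Suppose that the word contains $p\,w'p'$, where $p,p'$ are $P_j$-letters and $w'$ is a possibly empty word of short letters representing an element of $P_j$. Then replace this subword by one $P_j$-letter. Finding such a subword is a table lookup, and at most $L+1$ replacements occur.

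When the process stops, there is no $j$ for which two $P_j$-edges of the path lie in one coset of $P_j$. Otherwise choose such a pair with the fewest edges between them. The subpath $w'$ between them is closed up by at most one $P_j$-edge, and by minimality its non-trivial peripheral edges are isolated in this cycle. They are short by \ref{R:isolated}, so another replacement is possible.

The first and last letters are $P_i$-letters throughout, and their edges lie in $P_i$ and $wP_i$. So $w\in P_i$ if and only if a single letter remains.
\end{proof}

\begin{lem}\label{lem:geodesic}
The normal form on $G$ can be computed in time $O(n\log^{a+1}n)$.
\end{lem}

\begin{proof}
Cut the input into single letters and put each in normal form. In each round, replace consecutive pairs $u,v$ by $\nf(uv)$. There are $O(\log n)$ rounds. Every current word is the normal form of a subword of the input, so the total size is always $O(n)$. It therefore suffices to merge geodesic words $u,v$ of total size $N$ in time $O(N\log^aN)$.

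\emph{Cancelling.} We maintain an expression $uv=u'bv'$, with $u'$ a prefix of $u$, $v'$ a suffix of $v$, and $|b|_X\le2\sigma$. Initially $b=1$. Put $L_0=4\sigma+1$ and $L=8\sigma+1$. Suppose that a suffix $x$ of $u'$ and a prefix $y$ of $v'$, not both empty and of at most $L$ letters each, satisfy $|xby|_X\le2\sigma$. Then remove them and replace $b$ by $xby$. We test for this using Lemma \ref{lem:bounded}. Since $u$ and $v$ are geodesic, the numbers of letters removed from them differ by at most $2\sigma$. Hence each letter takes part in $O(1)$ tests.

When no move is possible, let $p$ be the path $u'bv'$, with $b$ spelled by a geodesic of $\Gamma$. Let $\gamma$ be any geodesic with the same endpoints. We claim that
\[\ell(p)\le\ell(\gamma)+\lambda,\qquad\text{where }\lambda=2L_0+8\sigma .\]
If $\ell(u')<L_0$ this is the triangle inequality. Otherwise consider the vertex of $u'$ at distance $L_0$ from its end. It is within $d_X$-distance $2\sigma$ of a vertex on $b$, $v'$ or $\gamma$. The side $b$ is too far away, and a vertex on $v'$ would give another move. So it is close to $\gamma$, and
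\[\ell(\gamma)\ge(\ell(u')-L_0)+(\ell(v')-L_0-2\sigma)-4\sigma .\]
This proves the claim.

\emph{Straightening.} Let $p_0,\dots,p_m$ be the vertices of $p$. By \ref{R:thin} and the claim, the $k$-th vertex of any such $\gamma$ is $p_ig$ for some pair $(i,g)$ with $|i-k|\le\lambda+2\sigma$ and $|g|_X\le2\sigma$. Let these pairs form layer $k$ of a graph, for $0\le k\le m$. Join $(i,g)$ in one layer to $(i',g')$ in the next by an edge for each letter that represents $g^{-1}p_i^{-1}p_{i'}g'$. The layers have bounded size, the edges are found by Lemma \ref{lem:bounded}, and each letter of $p$ takes part in $O(1)$ calls.

A forward scan finds the first layer in which $(m,1)$ is reachable from the node $(0,1)$ of layer $0$. A backward scan marks the nodes from which this target can be reached. A final forward scan follows, at each step, the least letter leading to a marked node. Nodes of one layer that represent the same element have the same outgoing edges, so this spells $\nf(uv)$.
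\end{proof}

\subsection{Conjugacy}

\begin{lem}\label{lem:parabolic}
In time $O(n\log^{a+1}n)$ one can decide whether a non-trivial $g\in G$ is conjugate into some $P_i$, and if so find a conjugate in $P_i$ of length $O(n)$.
\end{lem}

\begin{proof}
Let $N_0$ exceed the number of elements of $X$-length at most $4D$. Suppose that $g$ stabilises the coset $yP_i$, where $y$ is a closest point of this coset to $1$ in $\Gamma$. For some $1\le j\le N_0$ we have $|y^{-1}g^jy|_X>4D$. Consider the quadrilateral formed by $[1,y]$, the $P_i$-edge from $y$ to $g^jy$, the path $g^j[y,1]$, and the least geodesic $\gamma$ from $1$ to $g^j$. The first and third sides meet $yP_i$ only in an endpoint. By \ref{R:isolated}, $\gamma$ has an edge in $yP_i$.

The part of $\gamma$ before this edge and the part after it each have length $d(1,y)$ or $d(1,y)+1$. So the initial vertex $x$ of the edge is within distance $1$ of the midpoint of $\gamma$, and $x^{-1}gx\in P_i$. This leaves $O(1)$ candidates $x$, each of length $O(n)$. We test them with Lemmas \ref{lem:geodesic} and \ref{lem:bounded}.
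\end{proof}

We recall some standard geometry of hyperbolic spaces, see \cite[Chapters 9 and 10]{CDP}. There is $\kappa\ge1$, depending only on $\Gamma$, such that each loxodromic $g$ with stable translation length $\tau\ge\kappa$ has an \emph{axis} $A\colon\R\to\Gamma$ with the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A:translate} $A$ is a $(1,\kappa)$-quasi-geodesic, and $d(g^jA(s),A(s+j\tau))\le\kappa$ for all $j\in\Z$ and $s\in\R$.
\item\label{A:follow} For any vertex $o$ and any $m\ge1$, a geodesic $\alpha$ from $o$ to $g^mo$ has length within $\kappa$ of $m\tau+2d(o,A)$. If $\alpha$ is parametrised by signed distance from a middle vertex, there is $s_0$ such that $d(\alpha(s),A(s+s_0))\le\kappa$ whenever $\alpha(s)$ is defined and $|s|\le m\tau/2$.
\end{enumerate}
If $A$ is an axis of $g$, then $xA$ is an axis of $xgx^{-1}$.

\begin{lem}\label{lem:lox}
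Conjugacy of two loxodromic elements $g,g'$ can be decided in time $O(n\log^{a+1}n)$.
\end{lem}

\begin{proof}
By \ref{R:lox} we may replace both elements by a fixed power, and so assume that their translation lengths are at least $100(\kappa+\sigma)$. Let $\tau$ be that of $g$, and compute $\theta=d(1,g^2)-d(1,g)$. Then $|\theta-\tau|\le2\kappa$ by \ref{A:follow}. Let $N$ be a constant chosen below, and put $m=4(N+2)$. Compute the least geodesics $\alpha,\beta$ from $1$ to $g^m$ and to $g'^m$, parametrised from middle vertices. Put
\[y_\pm=\alpha(\pm N\theta),\qquad \beta^*=\beta|_{[-(N+2)\theta,\,(N+2)\theta]}.\]
If $\beta$ is too short for this, then the translation lengths differ and we answer no.

For each pair $b_\pm$ of elements of $X$-length at most $2\sigma$, search the label of $\beta^*$ for the first occurrence of $\nf\big((y_-b_-)^{-1}y_+b_+\big)$. If there is one, starting at the vertex $y$, put $x=y(y_-b_-)^{-1}$ and test whether $xgx^{-1}=g'$. Answer yes if some test succeeds. This uses $O(1)$ normal forms and string searches of size $O(n)$, and a positive answer is correct. Assume from now on that $g$ and $g'$ are conjugate, and let $A$ be an axis of $g$.

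\emph{Some search succeeds.} Let $g'=xgx^{-1}$. Apply \ref{A:follow} to $(\alpha,A)$ and to $(\beta,xA)$. By \ref{A:translate}, after multiplying $x$ on the right by a power of $g$, there is $\rho$ with $|\rho|\le\tau/2$ and
\[d(x\alpha(s),\beta(s+\rho))\le3\kappa\qquad\text{for }|s|\le(N+1)\theta .\]
Form a quadrilateral from this part of $x\alpha$, a subpath of $\beta^*$, and two sides of length at most $3\kappa+1$. The vertices $xy_\pm$ are more than $2\sigma$ away from the two short sides. By \ref{R:thin}, there are vertices $xy_-b_-$ and $xy_+b_+$ on $\beta^*$ with $|b_\pm|_X\le2\sigma$, and they occur in this order. The subpath between them is least, so its label is one of the strings we search for.

\emph{Every occurrence gives a conjugator.} Let $x$ come from any occurrence, put $g_1=xgx^{-1}$, and let $A'$ be an axis of $g'$. The points $xy_-$ and $xy_+$ are within $\kappa$ of $xA$ and within $\kappa+2\sigma$ of $A'$, in the same order on both. By hyperbolicity there are $s_1,s_2$, and a constant $\kappa'$ independent of $N$, such that
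\[d(xA(s_1+s),A'(s_2+s))\le\kappa'\qquad\text{for }0\le s\le2N\theta .\]
Both $g_1$ and $g'$ have translation length $\tau$. So for $0\le j\le N/2$, by \ref{A:translate}, the element $g'^{-j}g_1^j$ moves both $xA(s_1)$ and $xA(s_1+N\theta)$ by at most $\epsilon=2\kappa+2\kappa'$. Take $R,N_1$ from \ref{R:acyl}, and choose $N\ge\max\{R+\kappa,2N_1\}$. Then two of these elements coincide. Thus $g_1^j=g'^j$ for some $j>0$, and $g_1=g'$ by \ref{R:lox}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relhyp}]
Lemma \ref{lem:geodesic} computes the normal form. By Lemma \ref{lem:parabolic} we can tell whether an element is trivial, conjugate to a non-trivial element of some $P_i$, or loxodromic. Conjugate elements are of the same kind. By \ref{R:malnormal}, non-trivial elements of $P_i$ and $P_j$ are conjugate in $G$ exactly when $i=j$ and they are conjugate in $P_i$. Loxodromic elements are covered by Lemma \ref{lem:lox}.
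\end{proof}

\subsection{Free-by-cyclic groups}
The next lemma is only needed to make the exponent independent of the group on a random access machine.

\begin{lem}\label{lem:ram}
The word problem in a polynomial group can be solved in time $O(n\log^4n)$ on a random access machine.
\end{lem}

\begin{proof}
Mehlhorn, Sundar and Uhrig \cite{MSU} give a deterministic data structure for a growing family of strings. It tests equality in constant time. It creates a new string of length $l$, by joining or splitting existing ones, in time $O(\log l\,(\log m\log^*m+\log l))$ for the $m$-th operation. We store reduced words of $F$ together with their inverses. To multiply two of them, find the amount of cancellation by binary search, using splits and equality tests, and then join. If $l$ and $m$ are polynomial in $n$, a product takes time $O(\log^4n)$.

Write the group as $F\rtimes_\phi\langle t\rangle$. A word of non-zero height is non-trivial. A word of height zero and length $n$, once conjugated by $t^n$, equals a product of at most $n$ factors $\phi^k(x)^{\pm1}$, with $x$ in a basis of $F$ and $0\le k\le2n$. Each $\phi^{k+1}(x)=\phi^k(\phi(x))$ is a product of boundedly many words $\phi^k(y)^{\pm1}$. So $O(n)$ multiplications suffice, and all words involved have polynomial length.
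\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:poly}]
If $G$ is polynomial, apply Theorem \ref{thm:poly}. Otherwise, as $G$ is torsion-free, we can combine Theorems \ref{thm:structure} and \ref{thm:poly} with Proposition \ref{prop:relhyp}. On a random access machine we take $a=5$. On a Turing machine we take for $a$ the largest rank of a peripheral subgroup, or $0$ if there is none.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbit}]
Let $txt^{-1}=\phi(x)$ for $x\in F$. Question (2) asks whether $u$ and $v$ are conjugate in $G$. Question (1) asks whether $ut$ and $vt$ are conjugate by an element of $F$. This is the same as being conjugate in $G$, because a conjugator can be multiplied by any power of $ut$.
\end{proof}

\section{A perspective on polynomial groups}\label{sec:perspective}

Lemma \ref{lem:split} suggests an induction on the rank, and one part of it is easy. An element of an edge group is determined by its height. So membership in an edge group reduces to the word problem in a vertex group, and removing pinches does not make words long. However, even a single chain of nested pinches can be slow.

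\begin{ex}
View $\Z^2=\langle x,t\rangle$ as an HNN extension of $\langle t\rangle$, with $h(x)=0$ and $h(t)=1$. Reducing $x^nt^nx^{-n}$ takes $n$ pinches. If we read the piece $t^n$ at each of them, we spend quadratic time.
\end{ex}

In general we must decide whether $x\,C'[k]\,y\in C$ in time governed by $|x|+|y|$, however large $k$ is. Conjugacy presents a second obstacle. A cyclically reduced word is only well defined up to a rotation and a shift, and trying every rotation already takes quadratic time. We need a rule that picks the shift before the rotation is known.

Both obstacles concern the relative position of two cosets $C$ and $zC'$ of transverse subgroups. Think of these as lines parametrised by height. Either they are parallel, or there is a distinguished height at which they pass each other.

\begin{ex}
In the group above let $C=\langle t\rangle$, $C'=\langle xt\rangle$ and $z=x^jt^i$. The line $zC'$ meets $C$ at height $i-j$. This number is bounded by $|z|$. It does not change when $z$ is multiplied on the right by an element of $C'$, and it increases by $p$ when $z$ is multiplied on the left by $t^p$.
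\end{ex}

Non-parallel lines need not meet in general. We will show that a height with these three properties exists nonetheless.

\section{Solving the word and conjugacy problems for polynomial groups}\label{sec:poly}

\subsection{Centre functions and the induction}

\begin{defn}\label{def:centre}
Let $C,C'$ be transverse subgroups of a polynomial group. An element $z$ is \emph{flexible} for $(C,C')$ if $C\cap zC'z^{-1}\ne1$, and \emph{rigid} otherwise. This depends only on the double coset $CzC'$. A \emph{centre function} for $(C,C')$ is an integer-valued function $\zeta$ on the rigid elements, together with a positive \emph{period} $M\in h(C)\cap h(C')$, such that:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C:period} $C[M]\,z=z\,C'[M]$ for every flexible $z$;
\item\label{C:equiv} $\zeta(azb)=\zeta(z)+h(a)$ for every rigid $z$ and all $a\in C$, $b\in C'$;
\item\label{C:bound} $|\zeta(z)|=O(|z|+1)$.
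\end{enumerate}
\end{defn}

A positive multiple of a period is again a period. By \ref{C:period}, flexibility can be tested with one instance of the word problem. We prove the following statement by induction on $r$.

\begin{enumerate}[label=$(S_r)$]
\item In a polynomial group of rank at most $r$, one can compute a normal form and solve the conjugacy problem in time $O(n\log^rn)$. Every pair of transverse subgroups has a centre function computable in that time.
\end{enumerate}

If $r=0$ the group is infinite cyclic and every element is flexible, so $(S_0)$ is clear.

\smallskip
\textbf{Setup.} From now on $P$ has rank $r\ge1$, we assume $(S_{r-1})$, and we fix a splitting from Lemma \ref{lem:split} with Bass--Serre tree $T$. Fix a centre function for every pair $(C_e,C_f)$ with $e^+=f^+$. We denote all of them by $\zeta$, and let $M$ be a common period.

\subsection{Reducing path words}
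Our first lemma provides the alternative for the middle element described in the introduction.

\begin{lem}\label{lem:step}
Let $C,C'$ be edge groups in the same vertex group. Given words $x,y$ in this vertex group, and $k\in h(C')$ on a counter, one can decide whether $x\,C'[k]\,y\in C$ in time $O(l\log^{r-1}l)$, where $l=|x|+|y|+1$.
\end{lem}

\begin{proof}
First test whether $x$ is flexible for $(C,C')$. If it is, then by \ref{C:period} the answer depends only on $k$ modulo $M$, and we use the residue in place of $k$.

Suppose that $x$ is rigid and that $x\,C'[k]\,y=a\in C$. Then $y^{-1}=a^{-1}x\,C'[k]$ is rigid, and \ref{C:equiv} gives
\[h(a)=\zeta(x)-\zeta(y^{-1}).\]
Since $k=h(a)-h(x)-h(y)$, \ref{C:bound} yields $|k|\le Kl$ for a constant $K$. So if $x$ is rigid and $|k|>Kl$, we answer no without reading the rest of the counter.

In the remaining cases we have a word $z$ of length $O(l)$ to test. It lies in $C$ if and only if $h(z)\in h(C)$ and $z=C[h(z)]$. This is an instance of the word problem in the vertex group.
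\end{proof}

\begin{prop}\label{prop:reduce}
Given a path word of length $n$, in time $O(n\log^rn)$ one can compute a reduced path word of length $O(n)$ representing the same element.
\end{prop}

\begin{proof}
Cut the input into single letters, which are reduced path words. In each of $O(\log n)$ rounds, merge consecutive pairs of reduced words
\[u=\cdots e_2x_2e_1x_1,\qquad v=y_1f_1y_2f_2\cdots\]
as follows. A pinch in $uv$ can only occur at the junction. Put $k_0=0$. After $j-1$ pinches have been removed, the piece at the junction is
\[x_j\,C_{\bar e_{j-1}}[k_{j-1}]\,y_j ,\]
where the middle factor is absent for $j=1$. We keep $k_{j-1}$ on a counter and do not write this factor out.

If $e_j$ and $f_j$ exist and $f_j=\bar e_j$, we test whether this piece lies in $C_{e_j}$. For $j=1$ we do so directly, and for $j>1$ by Lemma \ref{lem:step}. If it does, we set $k_j=k_{j-1}+h(x_j)+h(y_j)$ and continue. Otherwise we stop, write out the middle factor as a \emph{block}, and copy the rest of $u$ and $v$. The result is reduced.

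At all times, a current word consists of input letters and of blocks $C_e[k]$. Each block replaces a subword of the input of height $k$, and so is at most a constant times as long as that subword. A pinch absorbs whole blocks, so the subwords replaced by different surviving blocks are disjoint. Hence the total length is $O(n)$ in every round, with a constant that does not depend on the round. Each piece is used in at most one test per round, so a round takes time $O(n\log^{r-1}n)$.
\end{proof}

In particular, we can solve the word problem in $P$, and compute distances between vertices of $T$ given by words, in time $O(n\log^rn)$.

\subsection{Constructing centre functions}

\begin{prop}\label{prop:centre}
Every pair $(C,C')$ of transverse subgroups of $P$ has a centre function computable in time $O(n\log^rn)$.
\end{prop}

\begin{proof}
Let $c,c'$ be the generators of $C,C'$ of positive height.

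\emph{Case 1: $c$ and $c'$ are elliptic.} Conjugating $C$ and $C'$ by fixed paths only multiplies $z$ by fixed words on both sides. So we may assume that $C$ and $C'$ lie in vertex groups, and that $z$ is a path word between the two vertices. Reduce it to $z_0e_1\cdots e_mz_m$. To $z_i$ associate the pair $(C_{e_i},C_{\bar e_{i+1}})$, with $C$ as first entry if $i=0$ and $C'$ as second entry if $i=m$. Only finitely many pairs can occur. By $(S_{r-1})$ they have centre functions, with a common period $M'$.

If all pieces are flexible, then $C[M']z=zC'[M']$. Conversely, suppose that $az=zb$ with $a\in C$ and $b\in C'$ non-trivial. The reduced words for the two sides differ by a shift. Comparing heights, all of its entries equal $-h(a)\neq0$, so all pieces are flexible. This proves \ref{C:period}.

If $z$ is rigid, let $z_i$ be its first rigid piece, and define
\[\zeta(z)=h(z_0e_1\cdots z_{i-1}e_i)+\zeta(z_i).\]
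A shift does not change $i$. It adds $p_i$ to the first summand and subtracts $p_i$ from the second, so $\zeta(z)$ is well defined. Property \ref{C:equiv} follows from the formula. Property \ref{C:bound} and the running time follow from Proposition \ref{prop:reduce}.

\emph{Case 2: $c$ is hyperbolic.} Let $A\subset T$ be its axis, $\tau$ its translation length, and $o\in A$ a vertex. Let $\eta\colon A\to\R$ be the affine function with $\eta(o)=0$ and $\eta(cx)=\eta(x)+h(c)$. If $c'$ is hyperbolic, define $A',\tau',o',\eta'$ in the same way. If it is elliptic, let $o'$ be a vertex that it fixes. For rigid $z$ we will define a point $\pi(z)\in A$ with
\[\pi(azb)=a\pi(z)\quad(a\in C,\ b\in C'),\qquad d(o,\pi(z))=O(|z|+1).\]
Then $\zeta(z)=\lfloor\eta(\pi(z))\rfloor$ satisfies \ref{C:equiv} and \ref{C:bound}.

Note that we can compute the projection to $A$ of a vertex $y$ given by a word of length $O(n)$. Its signed distance from $o$ is $\frac12\big(d(c^{-j}o,y)-d(c^jo,y)\big)$ for any $j\ge d(o,y)$.

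If $c'$ is elliptic, then every $z$ is rigid, and we let $\pi(z)$ be the projection of $zo'$ to $A$.

Now let $c'$ be hyperbolic. If $A\cap zA'$ is longer than $\tau+\tau'$, then a commutator of $c$ and $zc'^{\pm1}z^{-1}$ fixes an edge. It has height zero, so it is trivial. Commuting hyperbolic elements have the same axis. Thus there are two possibilities, and the word problem distinguishes them.
\begin{itemize}
\item The elements $c$ and $zc'z^{-1}$ do not commute, and $A\cap zA'$ is empty or has length at most $\tau+\tau'$. Then $z$ is rigid. The projection of $zc'^jo'$ to $A$ is the same for all $j\ge d(o,zo')+\tau+\tau'$, and we call it $\pi(z)$.

\item The elements commute and $zA'=A$. Consider the two affine functions $\eta(x)$ and $\eta'(z^{-1}x)+h(z)$ on $A$. If $z$ is flexible, they have the same slope. Conversely, if the slopes agree, then $c^{\tau'}$ and $zc'^\tau z^{-1}$ have the same height and act in the same way on $A$, so they are equal. This gives \ref{C:period}, with any multiple of $\tau'h(c)$ in $h(C')$ as period.

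If the slopes differ, let $\pi(z)$ be the point where the two functions agree. Replacing $z$ by $azb$ moves this point by $a$. The difference of the slopes takes one of at most two fixed non-zero values, and the difference of the values at $o$ is $O(|z|+1)$. So $d(o,\pi(z))=O(|z|+1)$. We compute $\pi(z)$ from $h(z)$ and the positions of $zo'$ and $zc'o'$ on $A$.
\end{itemize}
In all cases we use $O(1)$ applications of Proposition \ref{prop:reduce} to words of length $O(n)$.

\emph{Case 3: $c$ is elliptic and $c'$ is hyperbolic.} Take a centre function $\zeta'$ for $(C',C)$ from Case 2, and put $\zeta(z)=\zeta'(z^{-1})+h(z)$.
\end{proof}

\subsection{Levelling and normal forms}
We now choose a canonical shift. Let $w=z_0e_1\cdots e_mz_m$ be reduced, and let $H_i$ be the height of the prefix ending just before $e_i$. For $0<i<m$, call $z_i$ flexible or rigid according to its type for $(C_{e_i},C_{\bar e_{i+1}})$. The \emph{level} of a rigid piece $z_i$ is
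\[H_i+h(e_i)+\zeta(z_i).\]
A shift adds $p_i$ to $H_i$. It preserves the types of the pieces and, by \ref{C:equiv}, their levels.

\begin{defn}\label{def:level}
Let $\xi\in\Z$. Let $\xi_i$ be the level of the last rigid piece before $e_i$, or $\xi$ if there is none. The \emph{$\xi$-levelling} of $w$ is the shift in which $p_i$ is the least element of $h(C_{e_i})$ with $H_i+p_i\ge\xi_i$.
\end{defn}

The numbers $H_i+p_i$ do not change if $w$ is shifted beforehand, and a shift is determined by these numbers. So, as a sequence of edges and of elements of vertex groups, the $\xi$-levelling depends only on the element represented by $w$. The entries $p_i$ can have quadratic sum, but the pieces stay short.

\begin{lem}\label{lem:level}
Let $w$ be reduced of length $n$, and let $0\le\xi<M$. In time $O(n\log^{r-1}n)$ one can compute words for the pieces of the $\xi$-levelling, of total length $O(n)$.
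\end{lem}

\begin{proof}
Scan $w$ from left to right, computing the type of each piece and $\zeta$ of each rigid piece. Keep $\xi_i-H_i$ on a counter. It differs from $p_i$ by a bounded amount, which is determined by its residue modulo $M$. We have
\[
\begin{aligned}
|p_{i+1}|&=O(|z_i|+1)&&\text{if $i=0$ or $z_i$ is rigid, by \ref{C:bound}},\\
|p_{i+1}-p_i|&=O(|z_i|+1)&&\text{if $z_i$ is flexible, since then $\xi_{i+1}=\xi_i$}.
\end{aligned}
\]
For flexible $z_i$, by \ref{C:period}, we may subtract the same multiple of $M$ from $p_i$ and $p_{i+1}$ in \eqref{eq:shift}. So the new piece has a word of length $O(|z_i|+1)$, which we write down without reading the counter.

For the other pieces we write out \eqref{eq:shift} in full, and reset the counter. Here $|p_i|$ is at most a constant times the length of the part of $w$ from the previous non-flexible piece up to $e_i$. These parts are disjoint, so the total length is $O(n)$.
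\end{proof}

\begin{prop}\label{prop:nf}
There is a normal form on $P$ computable in time $O(n\log^rn)$.
\end{prop}

\begin{proof}
Convert the input to a closed path word, reduce it, and take its $0$-levelling. Replace each piece by its normal form in its vertex group, and convert back. The result depends only on the element and has length $O(n)$.
\end{proof}

\subsection{Conjugacy}

\begin{prop}\label{prop:conj}
The conjugacy problem in $P$ can be solved in time $O(n\log^rn)$.
\end{prop}

\begin{proof}
Let $g,g'\in P$. We may assume that $h(g)=h(g')=k$. For a vertex $o$ of $T$, a middle vertex of $[o,go]$ is fixed by $g$ or lies on its axis. So we reduce $g$, conjugate it by the prefix leading to such a vertex, and reduce again. This gives an element of a vertex group if $g$ is elliptic. If $g$ is hyperbolic, then after moving the first piece to the end it gives a closed path word
\[w=e_1z_1\cdots e_mz_m\]
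all of whose powers are reduced, and $m$ is the translation length of $g$. The words obtained have length $O(n)$. Do the same for $g'$. If just one of the two elements is elliptic, they are not conjugate.

\emph{Elliptic elements.} Form a graph whose nodes are the two elements just found and the elements $C_e[k]$, for all edges $e$ with $k\in h(C_e)$. Each node comes with a vertex group. Join $C_e[k]$ to $C_{\bar e}[k]$, and join two nodes at the same vertex if they are conjugate in its vertex group.

An elliptic element fixes the geodesic between any two of its fixed vertices, and it is the unique element of height $k$ in the stabiliser of each edge of that geodesic. It follows that $g$ and $g'$ are conjugate if and only if their nodes are connected. The graph has bounded size, and it is built with $O(1)$ conjugacy tests in vertex groups on words of length $O(n)$.

\emph{Hyperbolic elements.} We may assume that both translation lengths equal $m$. Then $g$ and $g'$ are conjugate if and only if some $x\in P$ carries the oriented axis of $g$ to that of $g'$. Indeed, for such an $x$ the element $g'^{-1}xgx^{-1}$ has height zero and fixes the axis of $g'$, so it is trivial.

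The axis of $g$ is described by the bi-infinite periodic word $w^\infty=\cdots e_iz_ie_{i+1}\cdots$. Two bi-infinite reduced words describe oriented lines in the same $P$-orbit exactly when they differ by a translation of the indices and a shift.

Define the heights $H_i$ in $w^\infty$ starting from $H_1=0$, and apply Definition \ref{def:level} to $w^\infty$. Let $y_i$ be the resulting pieces. Note that $H_{i+m}=H_i+k$.
\begin{itemize}
\item If some piece is rigid, then $\xi$ plays no role and $\xi_{i+m}=\xi_i+k$. Hence $p_{i+m}=p_i$ and $y_{i+m}=y_i$.
\item If all pieces are flexible, then $p_{i+Mm}=p_i-Mk$, and increasing $\xi$ by $M$ increases every $p_i$ by $M$. By \ref{C:period}, we have $y_{i+Mm}=y_i$, and $y_i$ depends only on $\xi$ modulo $M$.
\end{itemize}
In both cases the levelling is encoded by the cyclic string
\[\Sigma(w,\xi)=e_1\nf(y_1)\,e_2\nf(y_2)\cdots e_{Mm}\nf(y_{Mm}).\]
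Here the normal forms are taken in the vertex groups, whose alphabets are disjoint from the set of edges. This string has length $O(n)$. We obtain it by applying Lemma \ref{lem:level} to $w^{M+2}$ and discarding the first and the last copy of $w$.

Let $w'$ be the word obtained from $g'$. We claim that $g$ and $g'$ are conjugate if and only if $\Sigma(w',0)$ is a rotation of $\Sigma(w,\xi)$ for some $0\le\xi<M$.

If it is, then the two levellings agree up to a translation of the indices. So the axes lie in one orbit. Conversely, suppose that $w'^\infty$ is obtained from $w^\infty$ by a shift and a translation of the indices. The shift does not affect any levelling. Translating the indices changes the origin of heights, which subtracts one constant $\xi$ from all the $H_i$ and all the levels. So the $0$-levelling of $w'^\infty$ is the $\xi$-levelling of $w^\infty$, re-indexed, and we may reduce $\xi$ modulo $M$. This proves the claim.

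The criterion is checked by $M$ string searches, each taking linear time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poly}}
Propositions \ref{prop:centre}, \ref{prop:nf} and \ref{prop:conj} establish $(S_r)$. The induction involves only finitely many groups and pairs of subgroups, so it defines a single Turing machine with finitely many tapes. This gives the bound $O(n\log^rn)$.

On a random access machine, we solve the word problems in Lemma \ref{lem:step} and Proposition \ref{prop:reduce} by Lemma \ref{lem:ram}. Proposition \ref{prop:reduce} then takes time $O(n\log^5n)$, whatever the rank. Each of the other procedures consists of $O(1)$ applications of Proposition \ref{prop:reduce}, a linear amount of further work, and calls to procedures for groups of smaller rank on inputs of total length $O(n)$. By induction on the rank, they all take time $O(n\log^5n)$. \qed

\end{document}
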